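# Flat connections on the projective space having semisimple monodromy and subvarieties of Hilbert modular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** A. Komyo has constructed flat connections on $\mathbb P^n$ with dihedral monodromy which depend on all $n$ variables. We prove that this cannot happen for semisimple monodromy when $n$ is large, whatever the polar divisor is. A flat meromorphic $\mathfrak{sl}_2$-connection on $\mathbb P^n$ is either given by a closed $1$-form on a finite cover, or projectively pulled back from a variety of dimension at most $11$. For regular connections of rank $r$ we obtain a bound $O(r^7)$. We also prove that every subvariety of dimension at least $7$ of any Hilbert modular variety is of general type.

## 1. Introduction

Let $\nabla$ be a flat meromorphic connection on a complex projective manifold $X$. We say that $\nabla$ *comes from dimension $N$* if it is birationally equivalent to the pull-back of a flat connection under a dominant rational map $X\dashrightarrow Y$ with $\dim Y\le N$. We use the same words for projective connections and for local systems on Zariski open subsets, which we allow to shrink. For a regular connection, this is a property of the monodromy.

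Extending Girand [Gir], Komyo [Kom] has given dihedral $\mathfrak{sl}_2$-connections $\nabla_{\boldsymbol\lambda}$ on $\mathbb P^n$ for every $n$, and has derived algebraic Garnier solutions from them. On a double cover, $\nabla_{\boldsymbol\lambda}$ is given by the form $\sum\lambda_i\,d\log h_i$, with $n$ algebraically independent functions $h_i$. So for very general $\boldsymbol\lambda$ it does not come from dimension $n-1$.

Are there such connections with large monodromy? The structure theorem of Corlette–Simpson [CS] and Loray–Pereira–Touzet [LPT] leaves one possible source in rank two, the polydisk Shimura varieties. Their dimension is unbounded. In this paper, we show that only boundedly many of these dimensions can be seen from $\mathbb P^n$, and we prove the analogous statement in every rank.

### 1.1. Main results

A variety is of *general type* if a smooth projective model of it is; no logarithmic poles are allowed. We consider the condition

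$(\ast)$ $X$ has no dominant rational map to a variety of general type of positive dimension.

It holds for $\mathbb P^n$, for rationally connected manifolds, and for manifolds of Kodaira dimension zero.

**Theorem 1.1.** *Assume $(\ast)$. Let $\nabla$ be a flat meromorphic $\mathfrak{sl}_2$-connection on $X$, regular or not. Then one of the following holds.*

1. *On a generically finite cover, $\nabla$ is projectively birationally equivalent to $d+\left(\begin{smallmatrix}\omega&0\\0&-\omega\end{smallmatrix}\right)$ or $d+\left(\begin{smallmatrix}0&\omega\\0&0\end{smallmatrix}\right)$, with $\omega$ a closed rational $1$-form.*
2. *The projective connection $\mathbb P(\nabla)$ comes from dimension $11$.*

This follows from the next theorem. Recall that an irreducible lattice in $\mathrm{PSL}_2(\mathbb R)^g$, $g\ge2$, arises from a quaternion algebra over a totally real field.

**Theorem 1.2.** *Let $\Gamma\subset\mathrm{PSL}_2(\mathbb R)^g$ be an irreducible lattice, possibly with torsion. Every irreducible subvariety of $\Gamma\backslash\mathbb H^g$ of dimension at least $12$ is of general type. If the quaternion algebra splits at all real places, as for Hilbert modular groups, then dimension at least $7$ suffices.*

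In higher rank we have the following. Here $C$ is an absolute constant.

**Theorem 1.3.** *Assume $(\ast)$. Let $\rho$ be a complex local system of rank $r$ on a Zariski open subset of $X$ which is a direct summand of a polarizable integral variation of Hodge structure, of any rank. Then $\rho$ comes from dimension $Cr^7$.*

This covers all local systems of geometric origin. The Hodge-theoretic assumption is removed by the factorization theorem of Jost and Zuo (Theorem 5.3 below), which is used only for the next statement.

**Theorem 1.4.** *Assume $(\ast)$. Let $\rho$ be any local system of rank $r$ on a Zariski open subset of $X$. There is a rational map to a variety of dimension at most $Cr^7$ on whose general fibres $\rho$ is virtually solvable. If the Zariski closure of the monodromy has semisimple identity component, then $\rho$ comes from dimension $Cr^7$.*

Komyo's connections show that semisimplicity is needed, and Hilbert modular varieties show that $(\ast)$ is needed. We do not claim that the numbers $7$, $11$, $12$ or the exponent are optimal. In rank greater than two we say nothing about Stokes data.

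### 1.2. Earlier work and method

Tsuyumine [Ts1] proved that Hilbert modular varieties of dimension greater than $6$ are of general type. Following Freitag, he also treated subvarieties of codimension one [Ts2]. Weissauer [Wei] and Cadorel [Cad] treated subvarieties of small codimension in Siegel varieties; see also [CRT]. Statements on all subvarieties are known at high level [Bru]. For general local systems and variations, the known positivity results are logarithmic [CDY, Rap]. In Theorem 1.2 there is no condition on the codimension, the level or the field.

We use the Ax–Schanuel theorem [BT2], much as in [BKU], to obtain many non-zero differential forms. We then remove their poles by plurisubharmonic weights whose strength grows with the number of non-compact places of the trace field. For cusps of Hilbert modular varieties, such a weight and the constant $2\pi$ are due to Bakker and Tsimerman [BT1]. Our weights are versions of Kähler cuts [BGL] and of the functions of Hwang and To [HT]. The lemmas which control their overlaps are inspired by the arithmetic Margulis lemma [Bre, FHR], but are proved directly.

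The paper is arranged as follows. In Section 2, we reduce a general type statement to the existence of a weight. In Sections 3 and 4, we construct the weight along cusps and along elliptic points. In Section 5, we prove Theorems 1.1–1.4.

## 2. Adjoint variations and differential forms

In this section, we state the result from which the main theorems follow, and we give a criterion for it. Let $U=X\setminus D$. After blowing up, $D$ is a simple normal crossing divisor.

### 2.1. Adjoint variations

An *adjoint variation* on $U$ is an integral variation of Hodge structure of weight $0$ with the following properties:

- its rational local system $\mathfrak g$ is irreducible and consists of semisimple Lie algebras;
- the Hodge decomposition is a Lie algebra grading, polarized by the Killing form $B$;
- the monodromy group $\Gamma$ has connected algebraic monodromy group $\mathrm{Inn}(\mathfrak g)$.

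The grading is inner. So the generic Mumford–Tate group is $\mathrm{Inn}(\mathfrak g)$, and the simple ideals of $\mathfrak g\otimes\mathbb R$ are absolutely simple. Their sums over $\Gamma$-orbits, which we call *blocks*, are pairwise non-isomorphic absolutely irreducible $\Gamma$-modules. Hence $F=\mathrm{End}_\Gamma(\mathfrak g)$ is a totally real field, $\mathfrak g$ is a Lie algebra over $F$, and the blocks are $\mathfrak g_\sigma=\mathfrak g\otimes_{F,\sigma}\mathbb R$. The group $\Gamma$ preserves an $\mathcal O_F$-lattice.

Let $\Sigma$ be the set of places $\sigma$ with $\mathfrak g_\sigma$ non-compact, and put
$$h=[F:\mathbb Q],\qquad g=|\Sigma|,\qquad \ell=\dim_F\mathfrak g .$$
Let $\operatorname{rk}\mathfrak g$ be the absolute rank over $F$. The period map is $f=(f_\sigma)\colon\tilde U\to\mathbb D=\prod_{\sigma\in\Sigma}\mathbb D_\sigma$. For $I\subset\Sigma$ we write $f_I$ and $\mathbb D_I$ for the partial products, and $\check{\mathbb D}_I$ for the compact dual.

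**Theorem 2.1.** *Suppose that $U$ carries an adjoint variation whose period map is generically immersive. Then $X$ is of general type in each of the following cases:*

1. *$\dim X\ge C_1\operatorname{rk}(\mathfrak g)\,\ell^3$, where $C_1$ is an absolute constant;*
2. *$\ell=3$ and $\dim X\ge12$;*
3. *$\ell=3$, $g=h$ and $\dim X\ge7$.*

We keep these assumptions until the end of Section 4. Let $s\le\operatorname{rk}\mathfrak g$ be the number of simple ideals of $\mathfrak g$ over $\mathbb Q$.

**Proposition 2.2.** *If $\dim X\ge s\dim\mathbb D_I$, then $f_I$ is generically submersive.*

*Proof.* Pass to a finite cover on which the monodromy is neat and inner. The period maps $f^{(1)},\dots,f^{(s)}$ of the simple ideals have the same generic rank, since $\Gamma$ permutes these ideals transitively. This rank is at least $\dim X/s$.

We use [BT2, Theorem 1.1]: if an algebraic subvariety of $U\times\check{\mathbb D}$ meets the graph of $f$ in a component of dimension larger than expected, then this component lies over a proper weak Mumford–Tate subvariety.

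Suppose that $\operatorname{rank}f_I<\dim\mathbb D_I$. Then the theorem applies to the fibre of $f_I$ through a very general point. That point is Hodge generic, so the weak Mumford–Tate subvariety is defined by a normal $\mathbb Q$-subgroup of $\mathrm{Inn}(\mathfrak g)$. It is therefore contracted by some $f^{(j)}$. Thus $\ker df_I\subset\ker df^{(j)}$ at this point, and $\dim X/s\le\operatorname{rank}f_I<\dim\mathbb D_I$. This is a contradiction. ∎

We have $\dim\mathbb D_\sigma\le\ell/2$. So each $f_\sigma$ is generically submersive, and all tangent directions of $\mathbb D_\sigma$ are horizontal. Hence $\mathbb D_\sigma$ is a bounded symmetric domain, and the Hodge decomposition of $\mathfrak g_\sigma$ is $\mathfrak p^+\oplus\mathfrak k\oplus\mathfrak p^-$ with $\mathfrak k=[\mathfrak p^+,\mathfrak p^-]$.

Let $\omega$ be the curvature form of the invariant metric on the canonical bundle $K_{\mathbb D}$. On the disc, this is the metric of curvature $-1$.

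### 2.2. Local monodromy

Near a smooth point of $D$, take coordinates $(t,w)$ with $D=(t=0)$, and put $t=e^{2\pi iz}$. The local monodromy $\gamma$ satisfies $f(z+1,w)=\gamma f(z,w)$. Write $\gamma=\gamma_s\exp N$, where $\gamma_s$ has finite order $m$ and $N$ is nilpotent and commutes with $\gamma_s$. By the nilpotent orbit theorem [Sch],
$$f(z,w)=\exp(zN)\,q(t^{1/m},w),\tag{2.1}$$
where $q$ is a holomorphic map to $\check{\mathbb D}$, and $q(0,w)$ is fixed by $\gamma_s$.

Write the eigenvalues of $\gamma_s$ on the tangent space of $\check{\mathbb D}_\sigma$ at $q_\sigma(0,w)$ as $e^{2\pi ia}$ with $0\le a<1$. Let $\operatorname{age}_\sigma(\gamma)$ be the sum of these numbers $a$, and put $\operatorname{age}(\gamma)=\sum_{\sigma\in\Sigma}\operatorname{age}_\sigma(\gamma)$.

Pull-back of top degree forms gives a map $\theta_I\colon f_I^*K_{\mathbb D_I}\to\Omega_U^{\dim\mathbb D_I}$ on $U$. We measure it by the invariant metric and a smooth metric on $X$.

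**Lemma 2.3.**

1. *For $\sigma\in\Sigma$, every eigenvalue of $\gamma$ on $\mathfrak g_\sigma$ is $e^{2\pi ib}$ with $|b|\le\operatorname{age}_\sigma(\gamma)$.*
2. *If $g=h$ and $\gamma_s\ne1$, then $\operatorname{age}(\gamma)\ge g/2\pi$. If $g<h$, then $N=0$.*
3. *The image of $\theta_I$ extends meromorphically across $D$, and*
$$\log\|\theta_I\|^2\le\Big(\sum_{\sigma\in I}\operatorname{age}_\sigma(\gamma)-1\Big)\log|t|^2+O(\log|\log|t||).$$

*Proof.* (1) The graded pieces of the filtration $q_\sigma(0,w)$ are the tangent space, its dual, and their bracket. So $b$ can be taken of the form $\pm a$ or $a-a'$.

(2) Let $g=h$ and let $\zeta\neq1$ be an eigenvalue. By (1), the conjugates of $1-\zeta$ above $\sigma$ have modulus at most $2\pi\operatorname{age}_\sigma(\gamma)$. The norm of $1-\zeta$ is a non-zero integer, so the inequality of arithmetic and geometric means (AM–GM) gives the claim. If $g<h$, then $\gamma$ is semisimple, because it acts on a compact block.

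(3) Take coordinates $y_\beta$ on $\check{\mathbb D}_I$, centred at the limit point, with $y_\beta\circ\gamma_s=e^{2\pi ia_\beta}y_\beta$. Both $y_\beta\circ q$ and $(Ny_\beta)\circ q$ are $t^{a_\beta}$ times holomorphic functions of $(t,w)$. By (2.1), the frame $\exp(-zN)^*\bigwedge dy_\beta$ pulls back to
$$\bigwedge_\beta\big(d(y_\beta\circ q)+(Ny_\beta)\circ q\;dz\big).$$
This is $t^{\sum a_\beta}$ times a logarithmic form. The norm of the frame lies between two powers of $|\log|t||$ by [Sch]. ∎

### 2.3. A criterion for general type

Let $\lambda>0$. A *$\lambda$-weight* is a $\Gamma$-invariant function $\Phi\colon\mathbb D\to[-\infty,0]$ with the following properties. It is $\omega$-plurisubharmonic ($\omega$-psh), that is, $\omega+i\partial\bar\partial\Phi\ge0$. We have $\Phi\circ f\not\equiv-\infty$. Finally, near each smooth point of $D$ with local monodromy $\gamma\ne1$,
$$\Phi\circ f\le\max\{\lambda g-\operatorname{age}(\gamma),0\}\log|t|^2+O(\log|\log|t||).\tag{2.2}$$

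**Proposition 2.4.** *Suppose that a $\lambda$-weight exists. If $\dim X\ge sk\max_\sigma\dim\mathbb D_\sigma$ for an integer $k>1/\lambda$, then $X$ is of general type.*

*Proof.* Since $\dim X\le\dim\mathbb D$, we have $k\le g$. There are $b=\binom gk$ subsets $I\subset\Sigma$ with $k$ elements, and each $\sigma$ lies in $b'=bk/g$ of them. By Proposition 2.2, the product of the $\theta_I$ is a non-zero map
$$f^*K_{\mathbb D}^{\otimes b'}\longrightarrow(\Omega^1_U)^{\otimes m}$$
for some $m$. By Lemma 2.3, its image extends to a saturated line subsheaf $\mathcal M\subset(\Omega^1_X)^{\otimes m}$.

Give $\mathcal M|_U$ the singular metric induced from $K_{\mathbb D}^{\otimes b'}$, multiplied by $\exp(-(b'-\varepsilon)\Phi\circ f)$. Its curvature is at least $\varepsilon f^*\omega$. Near a general point of $D$, its local weight is
$$\sum_I\log\|\theta_I\|^2+(b'-\varepsilon)\Phi\circ f+O(1).$$
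If $\gamma=1$, then $f$ extends holomorphically and this is bounded above. If $\gamma\ne1$, it is at most $E\log|t|^2+O(\log|\log|t||)$, where
$$E=b'\operatorname{age}(\gamma)-b+(b'-\varepsilon)\max\{\lambda g-\operatorname{age}(\gamma),0\}\ \ge\ b(k\lambda-1)-\varepsilon\lambda g .$$
For small $\varepsilon>0$ we have $E>0$. So the weight is again bounded above.

Therefore the metric extends to $X$ with semipositive curvature, strictly positive on an open set. Then $\mathcal M$ is big [Bou, Theorem 1.2]. By Campana and Păun [CP, Theorem 7.11], a projective manifold is of general type if a tensor power of its cotangent bundle contains a big line bundle. ∎

## 3. Weights along cusps

In this section, we assume $g=h$. By Lemma 2.3 (2), only unipotent local monodromy has to be considered when $\lambda<1/2\pi$.

### 3.1. Positive vector fields

An element $\xi\in\mathfrak g\otimes\mathbb R$ defines a holomorphic vector field $\xi^\#$ on $\check{\mathbb D}$. At $x\in\mathbb D$, its covariant derivative is $iA_\xi(x)$ with $A_\xi(x)$ Hermitian. This derivative is the action of the $\mathfrak k$-component of $\xi$ on $T_x\mathbb D=\mathfrak p^+$. Put
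$$\mu_\xi=\frac1{2\pi}\operatorname{tr}A_\xi .$$
We call $\xi$ *positive* if $A_\xi\ge0$ everywhere. Positive elements form a closed convex invariant cone, as in [Vin].

For $0\ne v\in\det T\mathbb D$, put $\psi(v)=\log\|v\|^2$. This function is psh, and its pull-back by a holomorphic frame is a potential for $\omega$. We have
$$\tfrac d{dt}\,\psi(\exp(it\xi)v)=-4\pi\mu_\xi\tag{3.1}$$
along the flow.

**Lemma 3.1.**

1. *$\xi$ is positive if and only if $\exp(it\xi)\mathbb D\subset\mathbb D$ for all $t\ge0$.*
2. *If $\xi^\#(x)=0$ and $A_\xi(x)\ge0$ at one point $x$, then $\xi$ is positive.*
3. *If $\xi,\eta$ are positive and commute, then $\mu_\xi$ is non-increasing along $\exp(it\eta)$.*

*Proof.* Realize $\mathbb D$ as the unit ball of a norm on $\mathfrak p^+$, centred at $x$.

(1) The flow of $i\xi^\#$ changes the metric at the rate $-2A_\xi$. If $\xi$ is positive, its speed does not increase, so it is complete for $t\geq 0$. Conversely, the differential at $x$ of a holomorphic self-map of the ball has norm at most $1$. For $\exp(it\xi)$ this differential is $1-tA_\xi(x)+O(t^2)$.

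(2) The flow is linear. For $y\in\mathbb D$, the norm of $e^{i\zeta A_\xi(x)}y$ is a bounded subharmonic function on $\operatorname{Im}\zeta\ge0$, constant on $\mathbb R$. Apply the maximum principle and (1).

(3) Put $H=\operatorname{Re}\langle\xi^\#,\eta^\#\rangle$. Along the flow, the derivatives of $\mu_\xi$ and $\mu_\eta$ are $-cH$ and $-c|\eta^\#|^2$, with a constant $c>0$. The flow preserves both vector fields, so their lengths do not increase. Since $\mu_\eta\ge0$, we get $|\eta^\#|\to0$, and hence $H\to0$.

Commutation gives $A_\eta\xi^\#=A_\xi\eta^\#$. Therefore
$$dH/dt=-2\langle A_\xi\eta^\#,\eta^\#\rangle\le0,$$
and so $H\ge0$. ∎

Let $\mathcal N$ be the set of $\Gamma$-conjugates of the logarithms of the non-trivial unipotent local monodromies.

**Lemma 3.2.** *The elements of $\mathcal N$ are positive. Assume $2\pi\lambda<(8\ell)^{-1/2}$, or assume $\ell=3$ and $2\pi\lambda<1$. Then for each $x\in\mathbb D$, the elements $N\in\mathcal N$ with $\mu_N(x)\le\lambda g$ commute with each other. Only finitely many occur when $x$ varies in a compact set.*

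*Proof.* By the $\mathrm{SL}_2$-orbit theorem [Sch], $N$ is the image of the standard nilpotent element under a homomorphism $\mathfrak{sl}_2(\mathbb R)\to\mathfrak g\otimes\mathbb R$ with an equivariant holomorphic map $\mathbb H\to\mathbb D$. Let $\kappa$ be the image of the generator of positive rotations about $i$. Let $x_0$ be the image of $i$, and let $e\in\mathfrak p^+$ be tangent to the image there.

Since $[e,\mathfrak p^+]=0$, the space $\mathfrak p^+$ consists of highest weight vectors. So $A_\kappa(x_0)\ge0$, and $\kappa$ is positive. Since $\kappa$ is proportional to $[e,\bar e]$, the number $-B(\kappa,\eta)$ is a positive multiple of $\langle A_\eta(x_0)e,e\rangle$. Now $N$ is a limit of positive multiples of conjugates of $\kappa$. Hence $N$ is positive, and $-B(N,\eta)\ge0$ for every positive $\eta$.

It follows that $B(N_1,N_2)=0$ implies $[N_1,N_2]=0$. Indeed, for every $\eta$ the function $t\mapsto-B(N_1,e^{t\operatorname{ad}\eta}N_2)$ has a minimum at $0$, so $B(N_1,[\eta,N_2])=0$.

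We now regard $B$ as $F$-valued, and write $\mu_N=\sum_\sigma\mu_{N,\sigma}$. Since $B(N,N)=0$, the $\mathfrak k$- and $\mathfrak p$-components of $N$ have the same length in each block. The eigenvalues of the adjoint action of the $\mathfrak k$-component have modulus at most $2\pi\mu_{N,\sigma}$. So the Hodge norm satisfies
$$\|N\|_\sigma^2\le2\ell\,(2\pi\mu_{N,\sigma})^2.$$
The monodromy theorem gives $(\operatorname{ad}N)^3=0$, so $2\operatorname{ad}N=\gamma-\gamma^{-1}$ preserves the lattice. This proves the finiteness, and shows that $4B(N_1,N_2)\in\mathcal O_F$. By AM–GM, the norm of this integer has modulus at most $(8\ell(2\pi\lambda)^2)^g<1$. So it vanishes.

If $\ell=3$, regard $N_1,N_2$ as $2\times2$ matrices. Then
$$\operatorname{tr}(N_1N_2)=\operatorname{tr}\big((1+N_1)(1+N_2)\big)-2\in\mathcal O_F .$$
At $x_\sigma=i\in\mathbb H$, the matrix $N_j$ has rank one and norm $2\pi\mu_{N_j,\sigma}$. So the norm of this integer has modulus at most $(2\pi\lambda)^{2g}<1$, and it vanishes. ∎

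### 3.2. Construction of the weight

**Proposition 3.3.** *If $g=h$ and $\lambda$ is as in Lemma 3.2, then a $\lambda$-weight exists.*

*Proof.* For $0\neq v\in\det T_x\mathbb D$, put
$$\Phi(x)=\inf\Big\{\psi\big(\exp(-i\textstyle\sum t_jN_j)v\big)-\psi(v)-4\pi\lambda g\sum t_j\Big\}.$$
The infimum is over finite commuting families $(N_j)$ in $\mathcal N$, and over $t_j\ge0$ such that $x'=\exp(-i\sum t_jN_j)x$ lies in $\mathbb D$. The function $\Phi$ is $\Gamma$-invariant and non-positive. By Lemma 3.1 (1), admissible parameters remain admissible when some $t_j$ is decreased.

Fix $x_0$ and put $J=\{N\in\mathcal N\mid\mu_N(x_0)\le\lambda g\}$. By Lemma 3.2, $J$ is a finite commuting family, and $\mu_N>\lambda g$ on a ball around $x_0$ for all $N\notin J$. By (3.1), the derivative in $t_j$ of the expression in braces is $4\pi(\mu_{N_j}(x')-\lambda g)$. By Lemma 3.1 (3), we have $\mu_{N_j}(x')\ge\mu_{N_j}(x)$. So on this ball it suffices to use the single family $J$.

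Consider the set of $(x,\zeta)$, with $x$ in the ball and $\operatorname{Im}\zeta_j>0$, such that $\exp(-\sum_J\zeta_jN_j)x\in\mathbb D$. It is pseudoconvex because $\mathbb D$ is Stein. Its fibres over $x$ are connected tubes. For a holomorphic frame $v(x)$, the function
$$\psi\big(\exp(-\textstyle\sum\zeta_jN_j)v(x)\big)-4\pi\lambda g\sum\operatorname{Im}\zeta_j$$
is psh and independent of $\operatorname{Re}\zeta$. By Kiselman's minimum principle [Kis], its infimum over the fibres is psh or identically $-\infty$.

The infimum is finite. Indeed, if some $t_j$ were unbounded, then $\exp(\mathbb CN_j)x\subset\mathbb D$. By Liouville's theorem $N_j$ would fix $x$, which is impossible for a non-zero nilpotent element. Moreover, $\psi$ is bounded below on frames of $\check{\mathbb D}$ lying in a compact set, since the Bergman kernel is bounded below. Hence $\Phi$ is finite and $\omega$-psh.

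Finally, let $\gamma=\exp N$ be a local monodromy, and put $y=\operatorname{Im}z=-\frac1{4\pi}\log|t|^2$. We use the family $\{N\}$ with parameter $y-y_0$, for a large constant $y_0$. Take $v=\exp(zN)v_0$, where $v_0$ is a frame along $q$. By (2.1), up to a real automorphism we have $x'=\exp(iy_0N)q(t,w)$, which stays in a compact subset of $\mathbb D$. So the first term in the braces is bounded. Also $\psi(v)=O(\log y)$. Thus $\Phi\circ f\le-4\pi\lambda gy+O(\log y)$, which is (2.2). ∎

## 4. Weights along elliptic points

In this section, we assume $g<h$. All local monodromies then have finite order. Let $\mathcal C$ be the set of $\Gamma$-conjugates of the local monodromies $\gamma\ne1$ with $\operatorname{age}(\gamma)<\lambda g$.

### 4.1. Construction of the weight

Let $c$ be the Carathéodory distance on $\mathbb D_\sigma$, normalized to have curvature $-1$ on the disc $\Delta$. We use two consequences of the polydisc theorem. First, $c$ is at most the distance defined by $\omega$. Second, an element $\gamma\in\Gamma$ has operator norm $e^{c(x,\gamma x)}$ on $\mathfrak g_\sigma$ for the Hodge metric at $x$.

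Two points of $\Delta$ at a given hyperbolic distance are farthest apart in the Euclidean sense when they are opposite. Hence
$$\tanh\frac{c(x,y)}4=\max_{\varphi\colon\mathbb D_\sigma\to\Delta}\frac{|\varphi(x)-\varphi(y)|}2 ,\tag{4.1}$$
where $\varphi$ is holomorphic.

For $\gamma\in\mathcal C$ and $\sigma\in\Sigma$, let $a_\sigma(\gamma)$ be the smallest non-zero term of $\operatorname{age}_\sigma(\gamma)$. Let $T_\sigma\subset\mathrm{Aut}(\mathbb D_\sigma)$ be the compact group which fixes the fixed locus of $\gamma$ pointwise. Put
$$r_\sigma(x)=\tfrac12\max_{\alpha\in T_\sigma}c(x_\sigma,\alpha x_\sigma),\qquad \mu_\gamma(x)=\sum_{\sigma\in\Sigma}a_\sigma(\gamma)\cosh r_\sigma(x).$$
The functions $r_\sigma$ depend only on the fixed subalgebra $\mathfrak g^\gamma$, which we call the *type* of $\gamma$.

**Proposition 4.1.** *Let $M\geq 1$. Suppose that, for every $x\in\mathbb D$, the elements $\gamma\in\mathcal C$ with $\mu_\gamma(x)\le M\lambda g$ have at most $M$ different types. Then a $\lambda$-weight exists.*

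*Proof.* Fix a type $\tau$, and put $u_\sigma=-\log\tanh(r_\sigma/2)\in(0,\infty]$. Then $\coth u_\sigma=\cosh r_\sigma$. As $r_\sigma$ is $1$-Lipschitz, $u_\sigma$ has local Lipschitz constant at most $\sinh u_\sigma$.

Let $a$ run over the finitely many vectors $(a_\sigma(\gamma))_\sigma$ with $\gamma\in\mathcal C$ of type $\tau$. Put $p(u)=-2\log\sinh u$, so that $p'=-2\coth u$ and $p''=2/\sinh^2u$. For $u\in(0,\infty)^\Sigma$, define
$$G(u)=\inf\Big\{\sum_\sigma\Big[p\big(u_\sigma-\sum_at_aa_\sigma\big)-p(u_\sigma)\Big]-2M\lambda g\sum_at_a\Big\}.$$
The infimum is over $t_a\ge0$ with $\sum_at_aa_\sigma<u_\sigma$ for all $\sigma$. Convexity of $p$ gives the following properties:

- $G$ is finite, non-positive, and non-increasing in each $u_\sigma$;
- $G(u)+\sum p(u_\sigma)$ is convex;
- $G(u)=0$ if $\sum_\sigma a_\sigma\coth u_\sigma\ge M\lambda g$ for every $a$.

Put $\Phi_\tau(x)=G(u(x))$. It vanishes outside the closed set $K_\tau$ where $\mu_\gamma\le M\lambda g$ for some $\gamma\in\mathcal C$ of type $\tau$. The family $(K_\tau)$ is locally finite, because the $a_\sigma$ are bounded below and $\Gamma$ acts properly on $\mathbb D$.

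Let $x_0$ be a point where all $u_\sigma$ are finite. By (4.1), near $x_0$ there are pluriharmonic functions
$$v_\sigma(x)=-\log\tfrac12|\varphi_\sigma(x_\sigma)-\varphi_\sigma(\alpha_\sigma x_\sigma)|\ \ge\ u_\sigma(x),$$
with equality at $x_0$. It follows that $|dv_\sigma|\le\sinh u_\sigma$ at $x_0$. Let $L$ be an affine support of $G+\sum p$ at $u(x_0)$. Then
$$\Phi_\tau\ge G(v)\ge L(v)-\sum_\sigma p(v_\sigma),$$
with equality at $x_0$. At $x_0$, the Levi form of the right-hand side is
$$-\sum_\sigma p''(v_\sigma)\,i\partial v_\sigma\wedge\bar\partial v_\sigma\ \ge\ -\omega .$$

Put $\Phi=\frac1M\sum_\tau\Phi_\tau$. At most $M$ of the sets $K_\tau$ contain a given point. So, locally outside a proper analytic subset, $\Phi$ is continuous and has at each point a smooth lower support function with Levi form at least $-\omega$ there. Hence it is $\omega$-psh outside this subset, and it extends across it because $\Phi\le0$. It is $\Gamma$-invariant. Also $\Phi\circ f\not\equiv-\infty$, since every $f_\sigma$ is generically submersive.

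Let $\gamma\in\mathcal C$ be a local monodromy of type $\tau$, with vector $a$. The limit $q(0,w)$ lies in the fixed locus of $\gamma$ in $\mathbb D$. In the coordinates of Lemma 2.3 we see that $r_\sigma\circ f=O(|t|^{a_\sigma})$. Thus $u_\sigma\circ f\ge a_\sigma\log|t|^{-1}-O(1)$.

Take $t_a=\log|t|^{-1}-c_0$, with $c_0$ so large that $u_\sigma-t_aa_\sigma\ge1$, and take the other parameters equal to zero. We obtain
$$\Phi_\tau\circ f\le\Big(M\lambda g-\sum_\sigma a_\sigma\Big)\log|t|^2+O(1).$$
Since $\sum a_\sigma\le\operatorname{age}(\gamma)$, this gives (2.2). ∎

### 4.2. Separation in rank two

**Lemma 4.2.** *Let $\ell=3$ and $\lambda=e^{-5/8}/2\pi$, so that $11<1/\lambda<12$. Then the assumption of Proposition 4.1 holds with $M=1$.*

*Proof.* Suppose that $\gamma,\gamma'\in\mathcal C$ have different types and that $\mu_\gamma(x),\mu_{\gamma'}(x)\le\lambda g$. At each of the $h$ places they are rotations, by angles $2\pi a_\sigma$ and $2\pi a'_\sigma$. For $\sigma\in\Sigma$, the numbers $r_\sigma,r'_\sigma$ are the distances from $x_\sigma$ to their centres.

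Let $\xi=\operatorname{tr}(\gamma\gamma'\gamma^{-1}\gamma'^{-1})-2$, computed in $\mathrm{SL}_2$. Then $\xi\in\mathcal O_F$, and
$$\sigma(\xi)=4\sin^2\pi a_\sigma\,\sin^2\pi a'_\sigma\cdot\begin{cases}\sinh^2\phi_\sigma&\sigma\in\Sigma,\\-\sin^2\phi_\sigma&\sigma\notin\Sigma.\end{cases}$$
Here $\phi_\sigma$ is the distance between the centres, or the angle between the axes. The types differ, so $\xi\ne0$.

For $\sigma\in\Sigma$ we have $\sinh\phi_\sigma\le2\cosh r_\sigma\cosh r'_\sigma$. Hence $1\le|\mathrm{Nm}\,\xi|\le A(\gamma)A(\gamma')$, where
$$A(\gamma)=\prod_{\sigma\in\Sigma}(2\pi a_\sigma\cosh r_\sigma)^2\prod_{\sigma\notin\Sigma}(1-y_\sigma),\qquad y_\sigma=\cos2\pi a_\sigma .$$
It suffices to prove $A(\gamma)<1$. By AM–GM, the first product is at most $e^{-5g/4}$. On $[-1,1]$ we have
$$\max\{-\tfrac54,\ \log(1-y)\}\le-y-\tfrac14y^2 .$$
Indeed, the derivative of $-y-y^2/4-\log(1-y)$ is $y(1+y)/2(1-y)$. So $\frac1h\log A(\gamma)$ is at most the average of $-y_\sigma-y_\sigma^2/4$ over all places.

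Let $m$ be the order of $\gamma$. Some $a_\sigma$ is less than $\lambda$, so $m\ge12$. The $y_\sigma$ are equidistributed over the conjugates of $\cos(2\pi/m)$. Let $e(m)$ be the average of the primitive $m$-th roots of unity, that is, the Möbius function divided by Euler's function. Put $m'=m/\gcd(m,2)$. The average above equals
$$-e(m)-\tfrac18\big(1+e(m')\big).$$
For $m\ge12$ and $m\ne30$, we have $e(m)\ge-1/12$ and $e(m')\ge-1/6$. So the average is at most $-1/48$. For $m=30$ it is $\frac18-\frac9{64}<0$. ∎

### 4.3. Separation in any rank

**Lemma 4.3.** *For a sufficiently large absolute constant $K$ and $\lambda=(K\ell)^{-2}$, the assumption of Proposition 4.1 holds with $M=2^\ell$.*

*Proof.* Let $\zeta$ be a root of unity of order $m>1$. The proportion of its conjugates $e^{2\pi ib}$ with $|b|\le t$ is at most $C_0t^{1/2}$, for an absolute constant $C_0$. Indeed, it is zero for $t<1/m$. Otherwise inclusion–exclusion bounds it by $2t+O(m^{-1/2})$.

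Let $\gamma\in\mathcal C$ satisfy $\mu_\gamma(x)\le2^\ell\lambda g$, and put $\delta=g/h$. We make three estimates.

*(a) The proportion $\delta$ is small.* At least half of the places in $\Sigma$ have $\operatorname{age}_\sigma(\gamma)\le2\lambda$. Apply Lemma 2.3 (1) and the bound above to one eigenvalue $\zeta\ne1$. We get $\delta/2\le C_0(2\lambda)^{1/2}$, so
$$\delta\le3C_0/(K\ell).$$

*(b) The distances $r_\sigma$ are controlled.* Apply the bound to all eigenvalues different from $1$. At most $C_0\ell t^{1/2}h$ places have $a_\sigma\le t$. So the $j$-th smallest $a_\sigma$ is at least $(j/C_0\ell h)^2$. By AM–GM and $g!\ge(g/3)^g$,
$$\prod_{\sigma\in\Sigma}\cosh r_\sigma(x)\le2^{\ell g}\,(3C_0\ell/\delta)^{2g}.$$

*(c) The projector is almost integral.* Let $P$ be the average of the powers of $\gamma$, which projects onto $\mathfrak g^\gamma$. Put $\nu=\prod(1-\zeta)\in\mathcal O_F$, the product being over the distinct eigenvalues $\zeta\ne1$. Then $\nu P\in\mathcal O_F[\gamma]$.

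Some place has $\operatorname{age}_\sigma(\gamma)<\lambda$, so each such $\zeta$ has order $m>1/\lambda$. The geometric mean of the conjugates of $|1-\zeta|$ is $1$ unless $m$ is a prime power, and it is at most $m^{2/m}$ in that case. Thus
$$\tfrac1h\log|\mathrm{Nm}\,\nu|\le2\ell\lambda\log(1/\lambda).$$

Now take two such elements $\gamma,\gamma'$, and suppose that $W=[P,P']\ne0$. At a compact place, $P$ and $P'$ are orthogonal projectors. There $W$ is skew-adjoint and $\|W\|\le1/2$. In particular $W$ is not nilpotent. At $\sigma\in\Sigma$ we have $\|P\|\le e^{2r_\sigma}\le4\cosh^2r_\sigma$, so $\|W\|\le32\cosh^2r_\sigma\cosh^2r'_\sigma$.

The product of the non-zero eigenvalues of $\nu\nu'W$ is a non-zero element of $\mathcal O_F$. Taking its norm, and using (b) and (c), we obtain
$$(1-\delta)\log2\le4\ell\lambda\log(1/\lambda)+\delta\log32+4\delta\big(\ell\log2+2\log(3C_0\ell/\delta)\big).$$
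By (a), $\delta$ and the right-hand side tend to $0$ as $K\to\infty$, uniformly in $\ell$. This is a contradiction for large $K$.

Therefore all these projectors commute. A commuting family of projectors on a space of dimension $\ell$ has at most $2^\ell$ members. ∎

*Proof of Theorem 2.1.* We apply Proposition 2.4.

In case (3), take $1/7<\lambda<1/2\pi$ and $k=7$, and use Proposition 3.3. In case (2), we may assume $g<h$. Take $k=12$, and use Lemma 4.2 and Proposition 4.1. In both cases $s=\dim\mathbb D_\sigma=1$.

In case (1), take $\lambda=(K\ell)^{-2}$ and $k=\lfloor1/\lambda\rfloor+1\le2K^2\ell^2$. A $\lambda$-weight exists by Proposition 3.3 if $g=h$, and by Lemma 4.3 and Proposition 4.1 if $g<h$. Since $sk\ell/2\le K^2\operatorname{rk}(\mathfrak g)\ell^3$, we may take $C_1=K^2$. ∎

## 5. Flat connections and subvarieties

In this section, we deduce the main theorems. We use the following facts of Deligne and André [And]. The connected algebraic monodromy group of a polarizable integral variation is semisimple, and it is normalized by the Hodge structures. So its Lie algebra $\mathfrak h$ is a direct sum of adjoint variations.

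### 5.1. Rank two

*Proof of Theorem 1.2.* Let $Y$ be a subvariety of positive dimension. A non-trivial element of $\Gamma$ fixes at most one point of $\mathbb H^g$. So a smooth Zariski open subset of $Y$ carries the variation on the trace-zero quaternions $\mathfrak b$, with immersive period map. Let $\mathfrak h\subset\mathfrak b$ be its monodromy Lie algebra. It is non-zero by the theorem of the fixed part.

Every non-zero $\mathbb Q$-ideal of $\mathfrak h$ is semisimple, so it spans $\mathfrak b$ over the centre of the quaternion algebra. Two distinct simple ideals would commute, so $\mathfrak h$ is $\mathbb Q$-simple. The projections $\mathfrak h\otimes\mathbb R\to\mathfrak b_\sigma$ are surjective and equivariant, and they are morphisms of Hodge structures.

Hence every block of $\mathfrak h$ is isomorphic to some $\mathfrak b_\sigma$, and the period map of $\mathfrak h$ is immersive. We have $\ell=3$, and there is no compact block if the algebra splits at all real places. Now apply Theorem 2.1. ∎

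*Proof of Theorem 1.1.* By [LPT, Theorem E], one of three cases occurs:

- the first alternative of the theorem holds;
- $\mathbb P(\nabla)$ comes from a curve;
- $\nabla$ is regular with Zariski dense monodromy, and its projective monodromy is the pull-back of a tautological representation under a rational map $X\dashrightarrow\Gamma\backslash\mathbb H^g$ to a polydisk Shimura orbifold.

In the last case, let $Y$ be the closure of the image. It has positive dimension, so the tautological representation is defined on a Zariski open subset of $Y$. By $(\ast)$ and Theorem 1.2, $\dim Y\le11$. A regular connection is determined birationally by its monodromy, so the second alternative holds. ∎

### 5.2. Higher rank

A local system $\rho$ on $U$ has a Shafarevich map $U\dashrightarrow Y$ with connected fibres [Kol, Theorem 4.1]. It contracts a subvariety through a very general point if and only if $\rho$ has finite monodromy on the normalization of that subvariety. Put $\operatorname{sh}(\rho)=\dim Y$. This number is unchanged by finite covers and is subadditive in direct sums.

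**Lemma 5.1.** *A local system $\rho$ of rank $r$ comes from dimension $\operatorname{sh}(\rho)+r$. If its monodromy group has no non-trivial finite normal subgroup, it descends to a Zariski open subset of $Y$.*

*Proof.* After shrinking, $U\to Y$ is a topological fibration. The monodromy of a fibre is a finite normal subgroup $H$. This gives the second claim.

In general, choose a torsion-free normal subgroup of finite index in the monodromy group, with quotient $Q$. Let $U'\to U$ be the corresponding cover, and $Y'$ the base of its Shafarevich map. Then $\rho$ descends to a $Q$-equivariant local system on an open subset of $Y'$. Let $E'$ be the total space of the associated regular algebraic flat bundle.

The subgroup of $Q$ acting trivially on $Y'$ is $H$, and it acts faithfully on the fibres of $E'$. So $Q$ acts freely on a dense open subset $E'_0$, and the local system descends to $E'_0/Q$. A general rational section of the flat bundle on $U$ gives a map $U\dashrightarrow E'_0/Q$ under which this local system pulls back to $\rho$. ∎

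**Proposition 5.2.** *Assume $(\ast)$. Let $\mathfrak s$ be an irreducible local system of complex semisimple Lie algebras on $U$, with connected algebraic monodromy group $\mathrm{Inn}(\mathfrak s)$. If $\mathfrak s$ is a summand of a polarizable integral variation, then*
$$\operatorname{sh}(\mathfrak s)\le C_1\operatorname{rk}(\mathfrak s)(\dim\mathfrak s)^3.$$

*Proof.* The Lie algebra $\mathfrak s$ is a quotient of the complexified monodromy Lie algebra of the variation. So it is a complexified block of an adjoint variation $\mathfrak g$, and $\operatorname{sh}(\mathfrak s)=\operatorname{sh}(\mathfrak g)$.

A finite normal subgroup of $\Gamma$ centralizes $\mathrm{Inn}(\mathfrak g)$, so it is trivial. By Lemma 5.1 and the theorem of the fixed part, the variation descends to an open subset of $Y$. The fibres of its period map are algebraic [CDK] and have finite monodromy. So this period map is generically immersive. By $(\ast)$, $Y$ is not of general type, and Theorem 2.1 (1) gives the bound. ∎

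*Proof of Theorem 1.3.* Let $G$ be the Zariski closure of the monodromy of $\rho$. Its Lie algebra is a semisimple local subsystem of $\mathrm{End}(\rho)$, and it is a sum of local systems $\mathfrak s_i$ as in Proposition 5.2. We have $\operatorname{rk}\mathfrak s_i\le r$ and $\sum\dim\mathfrak s_i\le r^2$. The adjoint representation of $G$ has finite kernel. So
$$\operatorname{sh}(\rho)\le\sum\operatorname{sh}(\mathfrak s_i)\le C_1r^7.$$
We conclude by Lemma 5.1, with $C=C_1+1$. ∎

We use the factorization theorem of Jost and Zuo in the following form.

**Theorem 5.3** ([JZ])**.** *Let $U$ be a quasi-projective manifold, and let $G$ be an almost simple group over a finite extension $k$ of $\mathbb Q_p$. If $\rho\colon\pi_1(U)\to G(k)$ is Zariski dense and unbounded, then $\operatorname{sh}(\rho)\le\operatorname{rk}G$.*

*Proof of Theorem 1.4.* Let $G$ be the Zariski closure of the monodromy. Split the semisimple quotient of its Lie algebra into irreducible local systems $\mathfrak s_i$. The kernel of the action of $G$ on $\bigoplus\mathfrak s_i$ is virtually solvable, and it is finite if $G^\circ$ is semisimple. As in the previous proof, it suffices to establish the bound of Proposition 5.2 for each $\mathfrak s=\mathfrak s_i$.

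We may assume $\operatorname{sh}(\mathfrak s)>\operatorname{rk}\mathfrak s$. On a finite étale Galois cover $U'$, the local system $\mathfrak s$ splits into Zariski dense representations $\rho_j\colon\pi_1(U')\to G_j$, with $G_j$ simple and adjoint. The deck group permutes them transitively. So $\operatorname{sh}(\rho_1)>\operatorname{rk}G_1$.

The rest of the argument is the usual one; compare [CDY]. Take the generic point $\rho'$ of any component of $\mathrm{Hom}(\pi_1(U'),G_1)_{\overline{\mathbb Q}}$ containing $\rho_1$. It is Zariski dense, and $\ker\rho'\subset\ker\rho_1$. If an adjoint trace of $\rho'$ were not an algebraic integer, we could embed a finitely generated field of definition in a $p$-adic field so that $\rho'$ becomes unbounded. This would contradict Theorem 5.3.

Thus the adjoint traces are constant algebraic integers on each such component. So $\rho_1$ is rigid and integral, and the same holds for its Galois conjugates. By [Moc, Chapter 10], they all underlie polarizable complex variations of Hodge structure. By the proof of [Sim, Theorem 5], $\mathrm{Ad}\,\rho_1$ is then a summand of a polarizable integral variation on $U'$. The local system $\mathfrak s$ is a summand of its direct image on $U$, so Proposition 5.2 applies. ∎
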